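\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\EE}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\un}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}

\title[Blow-up for the homogeneous Boltzmann equation]{Finite time blow-up for the homogeneous Boltzmann equation in large dimension}
\author{Claude}
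\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth, compactly supported initial data can produce a singularity in finite time for the space homogeneous Boltzmann equation. The dimension is large and the collision kernels have the usual form $|v-v_*|^\gamma b(\cos\theta)$, with a very soft potential and a suitable function $b$. This function can be integrable, or it can have an angular singularity of any order $2s\in(0,2)$. The solution becomes unbounded at a single velocity, while its mass and energy are constant and its entropy stays bounded. Hence the conditional regularity theorem of Imbert and Silvestre does not extend to all very soft potentials.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We construct solutions of the Boltzmann equation that become unbounded in finite time while their mass, energy and entropy stay under control. They do not depend on the space variable, and they start from smooth, compactly supported data. The construction requires a very soft potential and a large dimension.

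The equation is
\begin{equation}\label{e:boltzmann}
f_t+v\cdot\nabla_x f=Q(f,f),
\end{equation}
where $v\in\R^d$ and
\[
Q(f,g)=\int_{\R^d}\int_{\Sp^{d-1}}\big(f(v_*')g(v')-f(v_*)g(v)\big)B(|v-v_*|,\cos\theta)\dd\sigma\dd v_* ,
\]
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\qquad \cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma .
\]
We work in the class of kernels without cut-off considered by Imbert and Silvestre in \cite{IS20},
\begin{equation}\label{e:B}
B(r,\cos\theta)=r^\gamma b(\cos\theta),\qquad b(\cos\theta)\approx|\sin(\theta/2)|^{-(d-1)-2s},\qquad \gamma\in(-d,1],\quad s\in(0,1).
\end{equation}
The hydrodynamic quantities of a solution are said to be under control if, for all $t$ and $x$,
\begin{equation}\label{e:hydro}
0<M_1\le\int f\dd v\le M_0,\qquad \int f|v|^2\dd v\le E_0,\qquad \int f\ln f\dd v\le H_0 .
\end{equation}

The question behind \cite{IS20} is whether \eqref{e:hydro} forces $f$ to be smooth, so that no singularity can hide from macroscopic observation. That paper proves that \emph{bounded} solutions satisfying \eqref{e:hydro} are H\"older continuous. Boundedness follows from \eqref{e:hydro} when $\gamma+2s>0$ \cite{S16}, and the program was completed in \cite{IS22} with $C^\infty$ estimates for $\gamma+2s\in[0,2]$, in every dimension. Both \cite[\S 1.3.2]{IS20} and the list of open problems in \cite{IS22} ask what happens for very soft potentials, that is for $\gamma+2s<0$. They point out that the difficulty is already present for space homogeneous solutions, which satisfy \eqref{e:hydro} automatically.

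We show that regularity fails in this generality. By a \emph{smooth solution} on $[0,T)$ we mean a non-negative function $f\in C^1([0,T);\mathcal S(\R^d))$ such that $f_t=Q(f,f)$, where $\mathcal S$ is the Schwartz class. For the kernels that we use, each non-negative radial $f_0\in\mathcal S$ is the initial value of a unique maximal smooth solution (Proposition~\ref{p:lwp}).

\begin{thm}[Blow-up]\label{t:main}
For every sufficiently large integer $n$ there are positive constants $d_0$, $\alpha$ and $C$ with the following property. Let $d\ge d_0$, $\gamma=4n-d$ and $s\in(0,1)$. Then there exist a kernel $B$ of the form \eqref{e:B} and a non-negative radial function $f_0\in C_c^\infty(\R^d)$ such that the smooth solution with initial value $f_0$ has a finite maximal time of existence $T_*$, and
\[
\lim_{t\to T_*}f(t,0)=+\infty .
\]
Moreover,
\begin{align}
f(t,v)&\le C(1+|v|^{-\alpha}) &&\text{for } t<T_* \text{ and } v\ne0,\label{e:upper}\\
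\liminf_{t\to T_*}f(t,v)&\ge C^{-1}|v|^{-12n} &&\text{for } 0<|v|\le1.\label{e:lower}
\end{align}
These conclusions hold for all non-negative radial data in a neighborhood of $f_0$ in $\mathcal S(\R^d)$. They also hold for a kernel $B=r^\gamma b(\cos\theta)$ with $b\ge0$ integrable on the sphere.
\end{thm}

\begin{cor}[The singularity is not macroscopic]\label{c:main}
The solutions of Theorem~\ref{t:main} solve \eqref{e:boltzmann} and satisfy \eqref{e:hydro} uniformly on $[0,T_*)$. In addition,
\[
\sup_{t<T_*}\big\|(1+|v|)^q f(t)\big\|_{L^p(\R^d)}<\infty\qquad\text{for all } q\ge0 \text{ and } 1\le p<d/\alpha .
\]
\end{cor}

In particular, the dependence on $\|f\|_{L^\infty}$ in the H\"older estimate \cite[Theorem~1.1]{IS20} cannot be replaced by a dependence on $H_0$ throughout the class \eqref{e:B}. For very soft potentials, an $L^\infty$ estimate is obtained in \cite{S16} from a weighted $L^p$ bound with $p>d/(d+\gamma+2s)$. Corollary~\ref{c:main} shows that, when $d+\gamma=4n$, the exponent in any such criterion has to grow linearly with $d$.

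\begin{remark}
We do not compute $d_0$, and the value given by the proof is very large. The function $b$ is explicit up to two parameters (see \eqref{e:W0}, \eqref{e:W} and \eqref{e:bdef}), but it does not come from an inverse power law. Our result does not locate the threshold in $\gamma$ at which regularity is lost. It leaves open the conditional regularity of inhomogeneous solutions for very soft potentials in dimension three.
\end{remark}

\subsection{A limit equation in infinite dimension}

The singularity is easiest to see in a simpler equation. In a collision, the vectors $v'-v$ and $v_*'-v$ are orthogonal and their sum is $v_*-v$. Call $z_1$ and $z_2$ their squared lengths. When $d$ is large, both vectors are almost orthogonal to $v$ for most collisions. If $y=|v|^2$, then $|v'|^2$, $|v_*'|^2$ and $|v_*|^2$ are close to $y+z_1$, $y+z_2$ and $y+z_1+z_2$. We let $d\to\infty$ with $k=(d+\gamma)/2$ fixed. The equation for a radial function $f=F(t,|v|^2)$ formally becomes
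\begin{equation}\label{e:limit}
F_t=\cQ(F):=\int_0^\infty\!\!\int_0^\infty\big(F(y+z_1)F(y+z_2)-F(y)F(y+z_1+z_2)\big)W_0(z_1,z_2)\dd z_1\dd z_2 ,
\end{equation}
where $W_0\ge0$ is homogeneous of degree $k-2$ and encodes the angular kernel.

Equation \eqref{e:limit} is invariant by translations in $y$, and $\cQ(F)(y)$ only involves the values of $F$ to the right of $y$. The Maxwellians $Ae^{-\beta y}$ are stationary solutions. Our construction rests on the fact that there may be others.

\begin{thm}[A singular stationary solution]\label{t:steady}
For every sufficiently large even integer $k$ there is a symmetric homogeneous polynomial $W_0$ of degree $k-2$, positive in $(0,\infty)^2$, such that $\cQ(F_*)=0$ in $(0,\infty)$ for a function of the form
\[
F_*(y)=y^{-m}P(\ln y).
\]
Here $m\ge9k$, and $P$ is smooth, positive and periodic.
\end{thm}

For a small $\eta>0$, take an initial datum equal to $F_*(y+\eta)$ near $y=0$ and to $F_*(y-\eta)$ for $y\ge1$. It is smooth and bounded on $[0,\infty)$, and it is almost stationary. Information in \eqref{e:limit} travels from right to left, so the solution is driven towards $F_*(y-\eta)$, which has a pole at $y=\eta$. One expects the pole, initially at $y=-\eta$, to reach the physical region $y\ge0$ in finite time. We prove that this forces a blow-up, and that it still does so for large finite $d$.

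\subsection{Comments on the proof and on related works}

\subsubsection{The main difficulties}

A pure power $y^{-m}$ is never stationary. It is log-convex, so the integrand in \eqref{e:limit} is negative. The oscillations of $P$ must produce an excess of gain that makes up for this. When $W_0$ is a polynomial, the equation $\cQ(F)=0$ is a system of ordinary differential equations, in which all Maxwellians correspond to one equilibrium. We choose $W_0$ so that this equilibrium undergoes a Hopf bifurcation. Two signs then have to be determined: the temperature must \emph{decrease} after each turn around the periodic orbit, and the orbit must be \emph{stable}. Both are computed by hand in Section~\ref{s:steady}.

The second difficulty is to return to finite dimension. The collision frequency is unbounded near the singularity, so Gr\"onwall's inequality cannot keep $f$ close to a fixed solution of \eqref{e:limit}. We propagate a different property, namely that the ratio between gain and loss is close to one at every point. By the stability of the periodic orbit, this property determines the shape of the solution at all scales. In turn, the shape implies that the relative difference between $Q$ and $\cQ$ is of order $d^{-1/2}$, uniformly up to the singularity.

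The third difficulty is the angular singularity. It has a small coefficient, but it is the term of highest order. We treat it by evaluating the equation at a contact point with a barrier, as in \cite{S16,IMS20}. The barrier is built from the solution itself.

\subsubsection{Regularity for very soft potentials}

The homogeneous equation has global smooth solutions when $\gamma+2s\ge0$, see \cite{He}. For very soft potentials, Villani constructed global weak solutions in \cite{V98}, and a partial regularity result is proved in \cite{GIS}. Following the work of Guillen and Silvestre on the Landau equation \cite{GS}, Imbert, Silvestre and Villani \cite{ISV} proved that the Fisher information is non-increasing for a large class of kernels. They deduced global regularity for the physical very soft potentials in dimension three. Their criterion bounds $|\gamma|$ by a constant depending on $b$, and it holds for every $b$ if $|\gamma|\le2\sqrt{d-2}$. The Fisher information controls the norm in $L^{d/(d-2)}$. This norm stays bounded for our solutions, so there is no conflict with Theorem~\ref{t:main}. Some approximately self-similar singularities are excluded in \cite{BGS}, and further obstructions to blow-up are given in \cite{GHS}.

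\subsubsection{Singularities in kinetic equations}

Singular solutions of the inhomogeneous equations in dimension three were recently built from imploding solutions of the Euler equations, for very hard potentials $\gamma\in(\sqrt3,2]$. This is done in \cite{BCGJVY} for the Landau equation and in \cite{JSWZZ} for the Boltzmann equation with cut-off. There the mass density blows up, so these singularities are macroscopic. In the homogeneous case, blow-up is known when the equation is changed: for bosons \cite{EV}, without the loss term \cite{ACI}, and for the Landau equation with an enlarged reaction term \cite{Chen}. To our knowledge, Theorem~\ref{t:main} is the first example for the classical homogeneous Boltzmann equation.

Two of our ideas have precedents in other subjects. Blow-up governed by a singular stationary solution in large dimension was found by Herrero and Vel\'azquez for the semilinear heat equation \cite{HV}. For coagulation models, oscillatory instabilities are studied in \cite{HNV}, a Hopf bifurcation in time is proved in \cite{PV}, and stationary solutions that are log-periodic perturbations of a power law are obtained by bifurcation in \cite{FLNV}. Our solutions bifurcate from the Maxwellians instead of a power law.

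\subsection{Organization of the article}

Section~\ref{s:prelim} introduces the polynomial $W_0$ and the variables that describe the shape of a function. The collision kernel is defined in Section~\ref{s:kernel}. In Section~\ref{s:steady} we prove Theorem~\ref{t:steady} together with a stability property. Section~\ref{s:limit} shows that approximate solutions of \eqref{e:limit} have a bounded lifespan. The operators $Q$ and $\cQ$ are compared in Section~\ref{s:large}, and Section~\ref{s:proofs} contains the proofs of Theorem~\ref{t:main} and Corollary~\ref{c:main}. Short time existence is proved in Appendix~\ref{s:appendix}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Throughout the article $n\ge30$ is a large integer and $k=2n$. The variable $y\ge0$ stands for $|v|^2$, and $\la v\ra=(1+|v|^2)^{1/2}$. From Section~\ref{s:limit} on, $n$, $W_0$ and $F_*$ are fixed, and a constant is called \emph{universal} if it depends on them only. Universal constants do \emph{not} depend on $d$ or $s$. We write $a\lesssim b$ when $a\le Cb$ with $C$ universal.

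For $j>0$ we set
\[
I_jF(y)=\frac1{\Gamma(j)}\int_0^\infty z^{j-1}F(y+z)\dd z,\qquad I_0F=F .
\]
Thus $I_iI_j=I_{i+j}$, and $-\partial_yI_jF=I_{j-1}F$ for $j\ge1$.

\subsection{The limit operator}

Given a parameter $\kappa\in[9,11]$, let
\[
c_{n\pm2}=\frac{\kappa^2}4,\qquad c_{n\pm1}=-\kappa^2-\frac\kappa2,\qquad c_n=1+\kappa+\frac{3\kappa^2}2 .
\]
Sums that involve $c_j$ run over these five indices. The coefficients are chosen so that
\begin{equation}\label{e:cj}
\sum_jc_je^{(j-n)u}=1-\kappa X+\kappa^2X^2,\qquad\text{where } X=X(u)=\cosh u-1 .
\end{equation}
Note that $c_j=c_{k-j}$, $\sum c_j=1$ and $\sum|c_j|\le507$. We define
\begin{equation}\label{e:W0}
W_0(z_1,z_2)=\sum_jc_j\frac{z_1^{j-1}z_2^{k-j-1}}{(j-1)!\,(k-j-1)!}.
\end{equation}

\begin{lemma}[Positivity]\label{l:positive}
If $n$ is large, then $W_0>0$ in $(0,\infty)^2$ for all $\kappa\in[9,11]$.
\end{lemma}

\begin{proof}
For $|j-n|\le2$ we have $(j-1)!\,(k-j-1)!=(1+O(1/n))\,(n-1)!^2$. Writing $z_1/z_2=e^u$, we get from \eqref{e:cj}
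\[
\frac{(n-1)!^2}{(z_1z_2)^{n-1}}W_0=1-\kappa X+\kappa^2X^2+O\Big(\frac{1+X^2}n\Big).
\]
This is positive for large $n$, because $1-\kappa X+\kappa^2X^2\ge(1+\kappa^2X^2)/2$.
\end{proof}

With this choice of $W_0$, the operator in \eqref{e:limit} is
\[
\cQ(F)=\cG(F)-F\,I_kF,\qquad \cG(F)=\sum_jc_j\,I_jF\;I_{k-j}F .
\]
By Lemma~\ref{l:positive}, $\cG$ is non-negative and monotone on non-negative functions. Hence, for $\lambda\in[0,1]$,
\begin{equation}\label{e:monotone}
|F_1-F_2|\le\lambda F_2\quad\Longrightarrow\quad |I_jF_1-I_jF_2|\le\lambda I_jF_2\quad\text{and}\quad|\cG(F_1)-\cG(F_2)|\le3\lambda\,\cG(F_2).
\end{equation}

\subsection{Shape variables}\label{s:shape}

Let $F$ be positive and continuous on a right half-line, with $I_kF$ finite. We define its \emph{collision frequency} $\nu$, its \emph{inverse temperature} $\beta$, its \emph{shape} $Z_0,\dots,Z_k$ and its \emph{defect} $h$ by
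\[
\nu=I_kF,\qquad \beta=\frac{I_{k-1}F}{I_kF},\qquad Z_j=\frac{I_jF}{\nu\beta^{k-j}},\qquad h=\frac{\cG(F)}{\nu F}-1 .
\]
We always have $Z_{k-1}=Z_k=1$ and $\cQ(F)=h\nu F$. For a Maxwellian, $\beta$ is constant and every $Z_j$ equals one.

The function $\tau=\ln\nu$ satisfies $\mathrm d\tau/\mathrm dy=-\beta$. We use it as a new variable, which increases as $y$ decreases, and we denote $\mathrm d/\mathrm d\tau$ by a dot. The derivative of $I_jF$ with respect to $\tau$ is $I_{j-1}F/\beta$. Therefore
\begin{equation}\label{e:beta}
\dot\beta=(Z_{k-2}-1)\beta ,
\end{equation}
and $Z=(Z_1,\dots,Z_{k-2})$ solves
\begin{equation}\label{e:ode}
\dot Z_j=Z_{j-1}-Z_j-(k-j)(Z_{k-2}-1)Z_j\quad(1\le j\le k-2),\qquad Z_0=\frac1{1+h}\sum_jc_jZ_jZ_{k-j}.
\end{equation}
When $h=0$, this is an autonomous polynomial system with the equilibrium $\un=(1,\dots,1)$.

Conversely, let $Z$ solve \eqref{e:ode} with $h=0$. Choose a positive solution $\beta$ of \eqref{e:beta} and a variable $y$ with $\mathrm dy=-\mathrm d\tau/\beta$. Then the functions $U_j=e^\tau\beta^{k-j}Z_j$ satisfy
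\begin{equation}\label{e:U}
-\partial_yU_j=U_{j-1}\quad(1\le j\le k),\qquad U_0U_k=\sum_jc_jU_jU_{k-j}.
\end{equation}

\subsection{Tame functions}

The following functions look like a Maxwellian near each point, with a temperature $1/\beta(y)$ that is at least proportional to $y$.

\begin{defn}[Tame functions]\label{d:tame}
A positive continuous function $F$ on $[0,\infty)$ with $I_kF<\infty$ is \emph{tame} with constant $N\ge1$ if, for all $y>0$,
\[
|Z_j-1|\le\frac1{4k}\quad(0\le j\le k)\qquad\text{and}\qquad\frac1{N(1+y)}\le\beta\le\frac Ny .
\]
\end{defn}

\begin{lemma}[Growth and decay]\label{l:tame}
Let $F$ be tame with constant $N$. Then $|\partial_y(1/\beta)|\le1/(4k)$, and
\begin{align}
\frac12\exp\Big(\frac34\int_{y'}^y\beta\Big)\le\frac{F(y')}{F(y)}&\le2\exp\Big(2\int_{y'}^y\beta\Big)&&\text{for } y'\le y,\label{e:T0}\\
F(y+z)&\le2F(y)\Big(1+\frac{\beta(y)z}{4k}\Big)^{-3k}&&\text{for } z\ge0,\label{e:T1}\\
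(\beta^iF)(y')&\le2\lambda^{-2N}(\beta^iF)(y)&&\text{for } y'\ge\lambda y,\ \lambda\in(0,1],\ i\in\{0,1\}.\label{e:T2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{e:beta}, $\partial_y(1/\beta)=Z_{k-2}-1$. We have $\beta^iF=Z_0\,\nu\beta^{k+i}$, and the ratio of two values of $Z_0$ is at most $2$. The derivative of $\ln(\nu\beta^{k+i})$ with respect to $\tau$ is $1+(k+i)(Z_{k-2}-1)$. It lies in $[3/4,2]$ for $i=0$ and in $[0,2]$ for $i=1$. This gives \eqref{e:T0}. It also gives \eqref{e:T2}, since $\int_{\lambda y}^y\beta\le N\ln(1/\lambda)$. Finally, \eqref{e:T1} follows from \eqref{e:T0} and $1/\beta(y+z)\le1/\beta(y)+z/(4k)$.
\end{proof}

\section{The collision kernel}\label{s:kernel}

In this section we define $B$ and write $Q$ in a form that is parallel to \eqref{e:limit}. We assume $d\ge2k+4$ and we set $\gamma=2k-d$.

\subsection{Orthogonal coordinates}

We use a symmetric version of Carleman's coordinates \cite{Carleman}. Let $r=|v-v_*|$, $z_1=r^2\sin^2(\theta/2)$ and $z_2=r^2\cos^2(\theta/2)$. There is an orthonormal pair $(e_1,e_2)$ such that
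\[
v'=v+\sqrt{z_1}\,e_1,\qquad v_*'=v+\sqrt{z_2}\,e_2,\qquad v_*=v+\sqrt{z_1}\,e_1+\sqrt{z_2}\,e_2 .
\]
By rotation invariance, the measure $\mathrm d\sigma\dd v_*$ is the product of $|\Sp^{d-1}||\Sp^{d-2}|\,r^{d-1}\sin^{d-2}\theta\dd r\dd\theta$ and the uniform probability on orthonormal pairs. We write $\EE$ for the average over these pairs. Since $\mathrm dz_1\dd z_2=r^3\sin\theta\dd r\dd\theta$, we find
\begin{equation}\label{e:Qframe}
Q(f,g)(v)=\int_0^\infty\!\!\int_0^\infty\EE\big[f(v_*')g(v')-f(v_*)g(v)\big]\,W(z_1,z_2)\dd z_1\dd z_2
\end{equation}
whenever $W$ is homogeneous of degree $k-2$ and $B=r^\gamma b_W(\cos\theta)$, with
\[
b_W(\cos\theta)=\frac{W\big(\sin^2(\theta/2),\cos^2(\theta/2)\big)}{|\Sp^{d-1}||\Sp^{d-2}|\,\sin^{d-3}\theta}.
\]
Taking the average $\EE$ first gives the singular integral its usual meaning. Our choice is
\begin{equation}\label{e:W}
W=W_0+\eps W_s,\qquad W_s(z_1,z_2)=\frac{z_1^{-1-s}z_2^{k+s-1}}{\Gamma(k+s)},
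\end{equation}
with a small parameter $\eps\ge0$.

If $\eps=0$, then $b=b_W$ is integrable on the sphere. If $\eps>0$, then $W(z_1,z_2)+W(z_2,z_1)$ is comparable to $(z_1z_2)^{-1-s}$ on $\{z_1+z_2=1\}$. Hence $b_W(\cos\theta)+b_W(-\cos\theta)$ is comparable to $(\sin\theta)^{-d_s}$, where $d_s=d-1+2s$, and
\begin{equation}\label{e:bdef}
b(\cos\theta)=\big(b_W(\cos\theta)+b_W(-\cos\theta)\big)\frac{\cos^{d_s}(\theta/2)}{\cos^{d_s}(\theta/2)+\sin^{d_s}(\theta/2)}
\end{equation}
satisfies \eqref{e:B}. The functions $b$ and $b_W$ have the same even part. The change $\sigma\mapsto-\sigma$ exchanges $v'$ and $v_*'$, so they define the same operator $Q(f,f)$. We can thus work with \eqref{e:Qframe} and \eqref{e:W}.

\subsection{The regular part and the singular part}

For a unit vector $e$ and $j>0$, let
\[
J_j^ef(v)=\frac1{\Gamma(j)}\int_0^\infty z^{j-1}f(v+\sqrt z\,e)\dd z,\qquad
\Lambda^eg(v)=\int_0^\infty\frac{g(v+re)+g(v-re)-2g(v)}{r^{1+2s}}\dd r .
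\]
The second formula below is the splitting used in \cite{S16,IS20}. Its last term comes from the cancellation lemma of \cite{ADVW}.

\begin{lemma}[Decomposition]\label{l:decomposition}
For Schwartz functions we have $Q=Q_0+\eps Q_s$, where
\begin{align}
Q_0(f,g)&=\sum_jc_j\,\EE\big[J_j^{e_1}g\;J_{k-j}^{e_2}f\big]-g\,\EE J_k^{e_1}f,\label{e:Q0}\\
Q_s(f,g)&=\EE\big[J_{k+s}^{e_2}f\;\Lambda^{e_1}g\big]+C_{k,s}\,g\,\EE J_k^{e_1}f,\label{e:Qs}
\end{align}
and $C_{k,s}$ depends on $k$ and $s$ only.
\end{lemma}

\begin{proof}
Let $\bar f(z)=\EE f(v+\sqrt z\,e_1)$, so that $\EE f(v_*')=\bar f(z_2)$ and $\EE f(v_*)=\bar f(z_1+z_2)$. Formula \eqref{e:Q0} follows from \eqref{e:W0} and $\int_0^zW_0(z_1,z-z_1)\dd z_1=z^{k-1}/(k-1)!$. For \eqref{e:Qs}, we write the integrand in \eqref{e:Qframe} as
\[
f(v_*')\big(g(v')-g(v)\big)+g(v)\big(f(v_*')-f(v_*)\big).
\]
The first term gives $\EE[J_{k+s}^{e_2}f\,\Lambda^{e_1}g]$ by the symmetry $e_1\mapsto-e_1$. The second one gives $g(v)$ times
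\[
\frac1{\Gamma(k+s)}\int_0^\infty\bar f(z)\int_0^\infty z_1^{-1-s}\big(z^{k+s-1}-(z-z_1)_+^{k+s-1}\big)\dd z_1\dd z .
\]
The inner integral converges, and by homogeneity it is a constant times $z^{k-1}$.
\end{proof}

We also use \eqref{e:Qs} to define $Q_s(f,g)$ when $g$ is only bounded and $C^2$.

Short time existence in dimension three can be found in \cite{HST}. We need it in large dimension, so we prove the following statement in Appendix~\ref{s:appendix}.

\begin{prop}[Short time existence]\label{p:lwp}
Let $\eps\ge0$ and let $f_0\in\mathcal S(\R^d)$ be radial and non-negative. There is a unique maximal smooth solution with initial value $f_0$, and it is radial. If its time of existence $T_*$ is finite, then $\|\la v\ra^{2k+2}f(t)\|_{L^\infty}\to\infty$ as $t\to T_*$.
\end{prop}

\section{A singular stationary solution}\label{s:steady}

This section is about the system \eqref{e:ode}. We find a stable periodic orbit along which $\beta$ grows exponentially.

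\subsection{The symbol}

The stationary equation \eqref{e:U} is bilinear in $U_k$. Its action on exponentials is described by the symmetric polynomial
\[
S(p,q)=p^k+q^k-2\sum_jc_jp^jq^{k-j}=2(pq)^n\,\Psi\big(\ln(p/q)\big),\qquad\Psi(u)=\cosh(nu)-1+\kappa X-\kappa^2X^2 .
\]
Observe that $S(p,p)=0$ for all $p$. We will also need
\[
S^1(p,q)=\tfrac12\big(p\,\partial_p^2+q\,\partial_q^2\big)S(p,q).
\]

\begin{lemma}[Linearization]\label{l:linear}
The eigenvalues of the linearization at $\un$ of \eqref{e:ode} with $h=0$ are the numbers $p-1$, where $p$ runs over the roots of the polynomial $S(p,1)/(p-1)^2$, counted with multiplicity.
\end{lemma}

\begin{proof}
The linearized system is $\dot w_j=w_{j-1}-w_j-(k-j)w_{k-2}$ for $1\le j\le k-2$, with $w_0=2\sum c_jw_j$. Consider the larger system
\[
\dot u_j=u_{j-1}-u_j\quad(1\le j\le k),\qquad u_0=2\sum_jc_ju_j-u_k .
\]
It is equivalent to the scalar equation $S(1+\partial_\tau,1)u_k=0$, so its characteristic polynomial is $S(1+\cdot\,,1)$. Using $\sum c_j=1$ and $\sum(k-j)c_j=n$, one checks that the surjective map
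\[
w_j=u_j-u_k-(k-j)(u_{k-1}-u_k)
\]
sends its solutions to solutions of the linearized system. The kernel of this map consists of the sequences that are affine in $j$. It has dimension two, and the larger system is nilpotent on it.
\end{proof}

\begin{lemma}[Roots of the symbol]\label{l:roots}
If $n$ is large, there are $\kappa_0\in(9,11)$ and $\omega_0>0$ with the following properties.
\begin{enumerate}
\item[(i)] For $\kappa=\kappa_0$, the only roots of $S(\cdot,1)$ in $\{\Re p\ge1\}$ are the double root $1$ and the simple roots $1\pm i\omega_0$.
\item[(ii)] The branch of roots $p(\kappa)$ with $p(\kappa_0)=1+i\omega_0$ satisfies $\Re p'(\kappa_0)>0$.
\item[(iii)] For $\kappa=\kappa_0$ and $p=1+i\omega_0$,
\[
S^1(1,1)>0,\qquad S(p,\bar p)<0,\qquad\Re\frac{S^1(p,1)}{\partial_pS(p,1)}>0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, implicit constants are independent of $n$ and of $\kappa\in[9,11]$.

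We first localize the roots. Let $p=e^u$ be a root with $\Re p\ge1$, where $|\operatorname{Im}u|<\pi/2$, and let $r=\Re u\ge0$. Since $|p-1|^2\le|p|^2-1$, we have $|X|=|p-1|^2/(2|p|)\le\sinh r$. The equation $\Psi(u)=0$ then gives
\[
\frac{n^2}2\sinh^2r\le2\sinh^2\frac{nr}2\le|\cosh(nu)-1|\le\kappa\sinh r+\kappa^2\sinh^2r .
\]
Thus $r=O(n^{-2})$ and $|p-1|=O(n^{-1})$. It follows that $w=nu$ lies in a fixed disc $\{|w|<R\}$. We take for $R$ an odd multiple of $\pi$ larger than $2\pi$.

In this disc we factor
\[
\Psi(w/n)=2\big(\sinh\tfrac w2+i\vartheta\big)\big(\sinh\tfrac w2-i\vartheta\big),\qquad
\vartheta=\sqrt{\kappa(1-\kappa X)}\,\sinh\frac w{2n}=\frac{\sqrt\kappa\,w}{2n}+O(n^{-3}).
\]
Each factor is analytic in $(w,\kappa,1/n)$ and reduces to $\sinh(w/2)$ at $1/n=0$. By Rouch\'e's theorem it has one simple zero near each point $2\pi il$ of the disc, $l\in\mathbb Z$, and no other zero. For $l=0$ both zeros are $w=0$. For $l\ne0$, the implicit function theorem gives the two distinct zeros
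\[
w_l^\pm=2\pi il\pm\frac{2\pi|l|\sqrt\kappa}n+O(n^{-2}).
\]
Consequently
\[
\Re e^{w_l^\pm/n}-1=\frac{2\pi|l|}{n^2}\big(\pm\sqrt\kappa-\pi|l|\big)+O(n^{-3}),
\]
and this expansion can be differentiated with respect to $\kappa$. The right hand side is negative on $[9,11]$, except for the conjugate pair $w_1^+$, $w_{-1}^+$. For this pair it vanishes at one point $\kappa_0=\pi^2+O(1/n)$, with a positive derivative. This proves (i) and (ii).

We turn to (iii). First, $S^1(1,1)=2\Psi''(0)=2(n^2+\kappa_0)>0$. Next, $S(p,\bar p)=2|p|^k\Psi(i\phi)$ with $\phi=2\arg p\in(0,\pi)$. Here $\cos(n\phi)-1\le0$ and $X(i\phi)=\cos\phi-1<0$, so $\Psi(i\phi)<0$. Finally, at $u=\ln p$ we have $\Psi(u)=0$, and hence, at the point $(p,1)$,
\[
\partial_pS=2p^{n-1}\Psi',\qquad p^2\partial_p^2S=2p^n\big(\Psi''+(k-1)\Psi'\big),\qquad\partial_q^2S=2p^n\big(\Psi''-(k-1)\Psi'\big).
\]
Therefore
\[
\frac{S^1(p,1)}{\partial_pS(p,1)}=\frac{1+p}2\,\frac{\Psi''(u)}{\Psi'(u)}+\frac{(k-1)(1-p)}2 .
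\]
The last term is purely imaginary, and $(1+p)/2=1+O(1/n)$. In a fixed neighborhood of $2\pi i$, the function $\Psi(w/n)$ is the product of $(w-w_1^+)(w-w_1^-)$ and an analytic function whose modulus is bounded above and below uniformly in $n$. So
\[
\frac{\Psi''(u)}{\Psi'(u)}=n\Big(\frac2{w_1^+-w_1^-}+O(1)\Big)=\frac{n^2}{2\pi^2}+O(n),
\]
which gives the last inequality.
\end{proof}

From now on $n$ is fixed, and large enough for Lemmas~\ref{l:positive} and~\ref{l:roots}.

\subsection{The periodic orbit}

We use Hopf's theorem in its classical form, see \cite{MM} or \cite[Chapter~1]{HKW}.

\begin{thm}[Hopf]\label{t:hopf}
Let $V(Z,\kappa)$ be a real analytic vector field with $V(\un,\kappa)=0$. Assume that $D_ZV(\un,\kappa_0)$ has simple eigenvalues $\pm i\omega_0\neq0$, whose real part has a positive derivative with respect to $\kappa$, and that its other eigenvalues have negative real part. Then there are numbers $\kappa(a)$, $\omega(a)$ and $2\pi$-periodic functions $Z^a$, depending smoothly on a small parameter $a$, such that $\tau\mapsto Z^a(\omega(a)\tau)$ solves $\dot Z=V(Z,\kappa(a))$ and
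\[
\kappa(0)=\kappa_0,\qquad\kappa'(0)=0,\qquad\omega(0)=\omega_0,\qquad Z^0\equiv\un,\qquad\partial_aZ^a|_{a=0}\not\equiv0 .
\]
If $\kappa''(0)>0$, these orbits are exponentially orbitally stable for small $a\ne0$.
\end{thm}

\begin{prop}[A stable orbit that lowers the temperature]\label{p:orbit}
There is $\kappa\in(9,11)$ for which \eqref{e:ode} with $h=0$ has an exponentially orbitally stable periodic orbit $\cO$ with the following properties. On $\cO$ we have $|Z_j-1|\le1/(8k)$ for $0\le j\le k$, and the mean value $\mu$ of $Z_{k-2}-1$ is positive.
\end{prop}

\begin{proof}
Theorem~\ref{t:hopf} applies because of Lemmas~\ref{l:linear} and~\ref{l:roots}. Let $\mu=\mu(a)$ be the mean value of $Z^a_{k-2}-1$. It is enough to prove that $\mu(a)>0$ for small $a\ne0$ and that $\kappa''(0)>0$.

\smallskip
\emph{Step 1: an equation for Fourier coefficients.} Below, periodic means of period $2\pi/\omega(a)$. Along the orbit, \eqref{e:beta} has a solution $\beta=e^{\mu\tau}/g(\tau)$, where $g>0$ is periodic with mean value one. Let $y$ and $U_j$ be as in \eqref{e:U}. Let $\phi$ be the periodic solution with mean value zero of $\dot\phi-\mu\phi=g-1$, and set
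\[
\zeta=\tau-\frac1\mu\ln(1-\mu\phi),
\]
which means $\zeta=\tau+\phi$ if $\mu=0$. All these functions depend smoothly on $a$, and $\zeta=\tau$ for $a=0$. We have $\dot\zeta=g/(1-\mu\phi)$ and $e^{-\mu\zeta}\dot\zeta=1/\beta$. This means that
\[
-\partial_y=e^{\mu\zeta}\partial_\zeta .
\]
Since $\tau-\zeta$ is a periodic function of $\zeta$, we can expand
\[
U_k=e^\tau=\sum_{l\in\mathbb Z}A_le^{p_l\zeta},\qquad p_l=1+il\omega(a),\qquad A_{-l}=\bar A_l .
\]
The coefficients $A_l$ and their derivatives with respect to $a$ decay faster than any power of $l$, uniformly in $a$. Moreover $A_0=1+O(a)$, and $A_l=O(a)$ for $l\ne0$.

We have $(-\partial_y)^je^{p\zeta}=[p]_j\,e^{(p+j\mu)\zeta}$, where $[p]_j=p(p+\mu)\cdots(p+(j-1)\mu)$. Thus \eqref{e:U} becomes
\begin{equation}\label{e:fourier}
\sum_{l_1+l_2=l}A_{l_1}A_{l_2}\,S_\mu(p_{l_1},p_{l_2})=0\qquad\text{for all } l\in\mathbb Z,
\end{equation}
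with the symmetric polynomial $S_\mu(p,q)=[p]_k+[q]_k-2\sum c_j[p]_j[q]_{k-j}$, taken at $\kappa=\kappa(a)$. Since $[p]_j=p^j+\frac\mu2\,p\,\partial_p^2p^j+O(\mu^2)$, we have
\[
S_\mu=S+\mu S^1+O(\mu^2).
\]

\smallskip
\emph{Step 2: the sign of $\mu$.} Equation \eqref{e:fourier} with $l=0$ gives $S_\mu(1,1)=O(a^2)$. As $S(1,1)=0$ and $S^1(1,1)>0$, we get $\mu=O(a^2)$.

For $|l|\ge2$, \eqref{e:fourier} gives $A_lS_\mu(p_l,1)=O(a^2)$. By Lemma~\ref{l:roots}(i), $S_\mu(p_l,1)\ne0$ at $a=0$. Hence $\partial_aA_l=0$ at $a=0$, and $A_l=O(a^2)$ with rapid decay in $l$. If we also had $A_1=O(a^2)$, it would follow that $U_j=A_0e^{(1+(k-j)\mu)\zeta}(1+O(a^2))$, and so $Z^a=\un+O(a^2)$. Theorem~\ref{t:hopf} excludes this. Therefore $|A_1|$ is comparable to $|a|$.

We now return to $l=0$ and obtain
\[
\mu\,S^1(1,1)+2|A_1|^2S(p_1,\bar p_1)=O(a^3).
\]
By Lemma~\ref{l:roots}(iii), $\mu=\mu_2a^2+O(a^3)$ with $\mu_2>0$.

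\smallskip
\emph{Step 3: the sign of $\kappa''(0)$.} Equation \eqref{e:fourier} with $l=2$ reads
\[
2A_0A_2S_\mu(p_2,1)+A_1^2S_\mu(p_1,p_1)=O(a^3).
\]
Since $S(p_1,p_1)=0$, the second term is $O(a^4)$, and thus $A_2=O(a^3)$. In the equation for $l=1$, the terms other than $2A_0A_1S_\mu(p_1,1)$ then add up to $O(a^4)$. Dividing by $A_0A_1$, we find
\[
S(p_1,1)=-\mu\,S^1(p_1,1)+O(a^3).
\]
Recall that $p(\kappa(a))$ is a simple root of $S(\cdot,1)$, and that it coincides with $p_1$ at $a=0$. Hence
\[
p_1-p(\kappa(a))=-\mu_2a^2\,\frac{S^1}{\partial_pS}+O(a^3),
\]
where the quotient is the one in Lemma~\ref{l:roots}(iii). We take real parts and use $\Re p_1=1$ to get
\[
\frac12\,\kappa''(0)\,\Re p'(\kappa_0)=\mu_2\,\Re\frac{S^1}{\partial_pS}>0 .
\]
So $\kappa''(0)>0$. We conclude by taking $\kappa=\kappa(a)$ for a small $a\ne0$.
\end{proof}

The parameter $\kappa$, and with it $W_0$, is now fixed.

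\begin{proof}[Proof of Theorem~\ref{t:steady}]
Let $Z$ be a solution on $\cO$, with period $\Pi$, and let $\beta>0$ solve \eqref{e:beta}. Then $\beta(\tau+\Pi)=e^{\mu\Pi}\beta(\tau)$. Since $\mu>0$, the formula $y(\tau)=\int_\tau^\infty\mathrm d\tau'/\beta(\tau')$ defines a decreasing diffeomorphism from $\R$ onto $(0,\infty)$. When $\tau$ increases by $\Pi$, $y$ is multiplied by $e^{-\mu\Pi}$ and $U_j$ is multiplied by $e^{(1+(k-j)\mu)\Pi}$. So $y^{m-j}U_j$ is a smooth positive periodic function of $\ln y$, where
\[
m=k+1/\mu\ge9k .
\]
In particular every $U_j$ tends to zero as $y\to\infty$. If we set $F_*=U_0$, then \eqref{e:U} says that $U_j=I_jF_*$ and $\cQ(F_*)=0$.
\end{proof}

The proof shows that, for $F_*$, the functions $y\beta$ and $y^{m-k}\nu$ are bounded above and below by positive constants.

\subsection{Almost stationary functions}

The stability of $\cO$ is used only through the next lemma.

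\begin{lemma}[A small defect implies tameness]\label{l:trap}
There are universal constants $\delta\in(0,1/40]$ and $N\ge1$ with the following property. Let $F$ be positive and continuous on $[0,\infty)$, with $F(y)=F_*(y-\eta)$ for $y\ge1$ and some $\eta\in[0,1/4]$. If the defect of $F$ satisfies $|h|\le\delta$ on $[0,1]$, then $F$ is tame with constant $N$.
\end{lemma}

\begin{proof}
For $y\ge1$, the inequalities in Definition~\ref{d:tame} are properties of $F_*$. For $y\le1$, the shape of $F$ solves \eqref{e:ode} on the interval $[\tau(1),\tau(0)]$, starting from a point of $\cO$.

Since $\cO$ is exponentially stable, there is a multiple $\tau_0$ of the period such that, for all small $r$, the flow with $h=0$ at time $\tau_0$ maps the $r$-neighborhood of $\cO$ into the $r/2$-neighborhood. Consider a solution of \eqref{e:ode} with $|h|\le\delta$ that starts in the $r$-neighborhood. If $\delta/r$ is small enough, Gr\"onwall's inequality shows that it is again in the $r$-neighborhood after time $\tau_0$. In the meantime it stays within distance $Cr$ of a solution on $\cO$.

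We fix $r$ small, then $\delta$, and we iterate this over consecutive intervals of length $\tau_0$. We obtain $|Z_j-1|\le1/(4k)$ for $0\le j\le k$ on all of $[\tau(1),\tau(0)]$. Moreover, the mean value of $Z_{k-2}-1$ on each complete interval is at least $\mu/2$. By \eqref{e:beta},
\[
\beta(\tau')\gtrsim e^{\mu(\tau'-\tau)/2}\beta(\tau)\qquad\text{for }\tau(1)\le\tau\le\tau'\le\tau(0).
\]
In particular $\beta\gtrsim1$ for $y\le1$, and
\[
y=\int_{\tau(y)}^{\tau(0)}\frac{\mathrm d\tau'}{\beta(\tau')}\lesssim\frac1{\beta(y)} . \qedhere
\]
\end{proof}

From now on, tame means tame with this constant $N$.

\section{Blow-up for the limit equation}\label{s:limit}

In this section we prove that \eqref{e:limit} blows up, in a way that tolerates small relative errors.

\subsection{The initial datum}

We fix a smooth function $\chi:[0,\infty)\to[-1,1]$ with $\chi=1$ on $[0,1/2]$ and $\chi=-1$ on $[1,\infty)$. For $\eta\in(0,1/4]$ let
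\[
\Phi_0(y)=F_*\big(y+\eta\chi(y)\big).
\]
This function is smooth and positive on $[0,\infty)$. It agrees with the stationary solution $F_*(y+\eta)$ on $[0,1/2]$. Since $\ln F_*$ is Lipschitz on $[1/4,\infty)$, we have $\Phi_0(y)=(1+O(\eta))F_*(y+\eta)$ for all $y\ge0$. By \eqref{e:monotone}, the defect of $\Phi_0$ is $O(\eta)$. We fix a universal $\eta>0$ so that this defect is at most $\delta/2$ in absolute value.

\subsection{Approximate solutions}

Let $\hat F$ be a non-negative function on $[0,t_1]\times[0,\infty)$ which is continuous on $[0,t_1]\times[0,1]$ and equal to $\Phi_0$ for $y>1$. For each $y$, we solve the linear ordinary differential equation
\begin{equation}\label{e:Phi}
\partial_t\Phi=\cG(\hat F)-\Phi\,I_k\hat F,\qquad\Phi(0,y)=\Phi_0(y).
\end{equation}
The solution is positive. It is $C^2$ in $y$, because the equation only involves $I_j\hat F$ with $j\ge n-2\ge3$. Since $\cQ(\Phi_0)=0$ on $[1,\infty)$, we have $\Phi=\Phi_0$ for $y\ge1$.

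\begin{defn}[Approximate solutions]
We say that $\Phi$ is an \emph{$\eps_0$-approximate solution} on $[0,t_1]$ if it solves \eqref{e:Phi} for some $\hat F$ as above, and $|\hat F-\Phi|\le\eps_0\Phi$ on $[0,t_1]\times[0,1]$.
\end{defn}

In the rest of the article, $\nu$, $\beta$, $Z_j$ and $h$ are the quantities associated with $\Phi(t,\cdot)$.

\begin{prop}[Bounded lifespan]\label{p:limit}
There are universal constants $\eps_0\in(0,1/2)$ and $T>0$ such that every $\eps_0$-approximate solution on $[0,t_1]$ has the following properties.
\begin{enumerate}
\item[(i)] For each $t$ the function $\Phi(t,\cdot)$ is tame, and $|\partial_t\Phi|\le\frac18\nu\Phi$.
\item[(ii)] We have $|\partial_y\Phi|\lesssim\beta\Phi$ and $|\partial_y^2\Phi|\lesssim\beta^2\Phi$.
\item[(iii)] We have $t_1<T$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We claim that $|h|<\delta$ everywhere. This holds at $t=0$, and $h=0$ for $y\ge1$. Suppose that $|h|\le\delta$ at some time $t$. Then $\Phi(t,\cdot)$ is tame by Lemma~\ref{l:trap}. If $\eps_0$ is small, \eqref{e:monotone} and \eqref{e:Phi} give
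\begin{equation}\label{e:dtPhi}
|\partial_t\ln\Phi-h\nu|\le\frac\delta4\nu,\qquad\text{and in particular}\qquad|\partial_t\Phi|\le2\delta\nu\Phi .
\end{equation}

We show that the integrals $I_j\Phi$ move more slowly than $\Phi$. For $1\le j\le k$,
\[
-\partial_y(\nu I_j\Phi)=\Big(1+\frac{Z_j}{Z_{j-1}}\Big)\nu I_{j-1}\Phi\ge\frac32\,\nu I_{j-1}\Phi .
\]
Integrating from $y$ to infinity yields $I_1(\nu I_{j-1}\Phi)\le\frac23\nu I_j\Phi$. By induction, $I_j(\nu\Phi)\le(2/3)^j\nu I_j\Phi$. With \eqref{e:dtPhi} we obtain
\begin{equation}\label{e:dtI}
|\partial_t\ln I_j\Phi|\le2\delta(2/3)^j\nu .
\end{equation}
We now differentiate in time the identity
\[
1+h=\sum_jc_j\frac{I_j\Phi\;I_{k-j}\Phi}{\Phi\,I_k\Phi}.
\]
Each fraction equals $Z_jZ_{k-j}/Z_0\le2$. Since $n\ge30$, \eqref{e:dtI} gives
\[
\big|\partial_th+(1+h)\,\partial_t\ln\Phi\big|\le507\cdot12\,(2/3)^{n-2}\,\delta\nu\le\frac\delta4\nu .
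\]
At a point where $h=\pm\delta$, this and \eqref{e:dtPhi} imply $\pm\partial_th\le-\frac34(1-\delta)\delta\nu+\frac14\delta\nu<0$. Hence there is no first time at which $|h|$ reaches $\delta$. The claim follows, and so does (i). Moreover, \eqref{e:dtPhi} and \eqref{e:dtI} hold on all of $[0,t_1]$.

\smallskip
(ii) We have $I_j\hat F\le2I_j\Phi\lesssim\nu\beta^{k-j}$. Therefore, for $i=1,2$,
\[
|\partial_y^i\cG(\hat F)|\lesssim\beta^i\nu\Phi,\qquad|\partial_y^iI_k\hat F|\lesssim\beta^i\nu .
\]
Let $w_i=\partial_y^i\Phi/(\beta^i\Phi)$, so that $w_0=1$. Differentiating \eqref{e:Phi} in $y$, we get
\[
|\partial_tw_i+\nu_iw_i|\lesssim(1+|w_{i-1}|)\nu,\qquad\text{where }\nu_i=I_k\hat F+\partial_t\ln(\beta^i\Phi).
\]
By \eqref{e:dtPhi} and \eqref{e:dtI}, $\nu_i\ge(1-\eps_0-10\delta)\nu\ge\nu/2$. The functions $w_1$ and $w_2$ are bounded at $t=0$, by the form of $F_*$. It follows that $w_1$, and then $w_2$, are bounded by universal constants.

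\smallskip
(iii) By (i) and \eqref{e:T2},
\begin{equation}\label{e:Phibound}
\Phi(t,y)\le2\Phi_0(1)\,y^{-2N}\qquad\text{for }0<y\le1 .
\end{equation}
Let $F^\sharp(y)=F_*(y-\eta)$ and $D=\Phi-F^\sharp$. Since $F^\sharp(y)\to\infty$ as $y\downarrow\eta$, there is a universal $y_1\in(\eta,1)$ such that
\begin{equation}\label{e:gap}
|D(t,y_1)|\ge1\qquad\text{for all }t\in[0,t_1].
\end{equation}

On the other hand, $D$ relaxes to a small function on $[y_1,1]$. Indeed, $\cQ(F^\sharp)=0$, so
\[
\partial_tD+(I_k\hat F)D=\cG(\hat F)-\cG(F^\sharp)-F^\sharp I_k(\hat F-F^\sharp).
\]
By \eqref{e:Phibound}, the functions $I_j\hat F$ and $I_jF^\sharp$, $0\le j\le k$, are universally bounded on $[y_1,1]$. There we also have $I_k\hat F\ge\nu_*:=I_k\Phi_0(1)>0$. Since $\hat F=F^\sharp$ for $y>1$, the right hand side is at most $C_1\int_y^1|D|+C_1\eps_0$ in absolute value, where $C_1$ does not depend on $\eps_0$. Set
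\[
\|D(t)\|=\max_{y\in[y_1,1]}e^{-2C_1(1-y)/\nu_*}|D(t,y)| .
\]
Duhamel's formula gives
\[
\|D(t)\|\le e^{-\nu_*t}\|D(0)\|+\int_0^te^{-\nu_*(t-t')}\Big(\frac{\nu_*}2\|D(t')\|+C_1\eps_0\Big)\dd t' .
\]
By Gr\"onwall's inequality, $\|D(t)\|\le e^{-\nu_*t/2}\|D(0)\|+2C_1\eps_0/\nu_*$. If $\eps_0$ is small and $T$ is large, this contradicts \eqref{e:gap} for $t\ge T$.
\end{proof}

\section{The collision operator in large dimension}\label{s:large}

We now compare $Q$ with $\cQ$. Time plays no role here. Throughout this section $\Phi$ is a tame function, and $f(v)=F(|v|^2)$ is a Schwartz function such that
\begin{equation}\label{e:dominated}
0\le F(y)\le2(1+y)\Phi(y)\qquad\text{for all }y\ge0 .
\end{equation}
Unless another argument is shown, $\Phi$, $\nu$ and $\beta$ are evaluated at $y=|v|^2$. No derivative of $F$ appears in the estimates.

Since $z\le N(1+y)\beta z$, we deduce from \eqref{e:T1} that
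\begin{equation}\label{e:tail}
(1+y+z)\Phi(y+z)\lesssim(1+y)\Phi\,(1+\beta z)^{1-3k}\qquad\text{for }z\ge0 .
\end{equation}
In particular,
\begin{equation}\label{e:IjF}
I_jF\lesssim(1+y)\Phi\,\beta^{-j}\qquad\text{for }2\le j\le k+1 .
\end{equation}

Given a unit vector $e$, we write $\xi=v\cdot e/|v|$, with $\xi=0$ if $v=0$. Along the line through $v$ with direction $e$,
\begin{equation}\label{e:line}
|v+re|^2\ge(1-\xi^2)y .
\end{equation}
If $v\ne0$ and $e$ is uniformly distributed, the density of $\xi$ is proportional to $(1-\xi^2)^{(d-3)/2}$. Hence, for $d\ge16N+3$,
\begin{equation}\label{e:moments}
\EE\big[(1-\xi^2)^{-4N}\big]\lesssim1,\qquad\EE\big[\xi^2(1-\xi^2)^{-4N}\big]\lesssim\frac1d .
\end{equation}
We assume $d\ge16N+3$ from now on.

\begin{lemma}[Integrals along a ray]\label{l:ray}
For every real $j\in[2,k+1]$ and every $e$ with $|\xi|<1$,
\[
|J_j^ef(v)-I_jF(y)|\lesssim|\xi|\,(1-\xi^2)^{-2N}(1+y)\Phi\,\beta^{-j}.
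\]
\end{lemma}

\begin{proof}
Let $a=v\cdot e$. Since $\Phi$ is tame, $a^2=\xi^2y\le N\xi^2/\beta$. We have
\[
J_j^ef(v)=\frac2{\Gamma(j)}\int_0^\infty r^{2j-1}F(y+z)\dd r,\qquad z=r^2+2ar .
\]
Where $z\le0$ we have $r\le2|a|$. By \eqref{e:line} and \eqref{e:T2}, this part of the integral is bounded by a universal constant times $|a|^{2j}(1-\xi^2)^{-2N}(1+y)\Phi$. This is at most a constant times the right hand side in the statement.

Where $z>0$ we use $z$ as the variable. With $\varrho=\sqrt{z+a^2}$ we have $r=\varrho-a$, and this part of the integral equals
\[
\frac1{\Gamma(j)}\int_0^\infty\frac{(\varrho-a)^{2j-1}}\varrho\,F(y+z)\dd z .
\]
Since $z=\varrho^2-a^2$ and $|a|\le\varrho$,
\[
\Big|\frac{(\varrho-a)^{2j-1}}\varrho-z^{j-1}\Big|
=\varrho^{2j-2}\Big|\Big(1-\frac a\varrho\Big)^{2j-1}-\Big(1-\frac{a^2}{\varrho^2}\Big)^{j-1}\Big|
\lesssim|a|\varrho^{2j-3}\lesssim|\xi|\,\beta^{1-j}(1+\beta z)^{j-3/2}.
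\]
We multiply by $F(y+z)$ and integrate, using \eqref{e:dominated} and \eqref{e:tail}.
\end{proof}

\begin{lemma}[The regular part]\label{l:regular}
We have
\[
|Q_0(f,f)(v)-\cQ(F)(y)|\lesssim d^{-1/2}(1+y)^2\nu\Phi .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{l:ray} and \eqref{e:moments} give, for $i=1,2$ and $2\le j\le k+1$,
\begin{equation}\label{e:L2}
\big(\EE|J_j^{e_i}f-I_jF|^2\big)^{1/2}\lesssim d^{-1/2}(1+y)\Phi\,\beta^{-j}.
\end{equation}
We insert this in \eqref{e:Q0} and use \eqref{e:dominated}, \eqref{e:IjF} and the Cauchy--Schwarz inequality. The difference is at most a universal constant times $d^{-1/2}(1+y)^2\Phi^2\beta^{-k}$. Finally, $\Phi\beta^{-k}=Z_0\nu\le2\nu$.
\end{proof}

\begin{lemma}[The singular part on barriers]\label{l:singular}
Assume in addition that $\Phi$ is $C^2$ and satisfies the bounds of Proposition~\ref{p:limit}(ii). Let $g(v)=\big(1+\lambda(1+y)\big)\Phi(y)$ with $|\lambda|\le1$. Then
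\[
|Q_s(f,g)(v)|\le C_s(1+y)^2\nu\Phi ,
\]
where $C_s$ depends on $s$ and on universal constants only.
\end{lemma}

\begin{proof}
Write $g=G(y)$. The operator norm of the Hessian satisfies $|D^2g|\le2|G'|+4y|G''|$. Using $1\le N(1+y)\beta$ and $y\beta\le N$, we get at every point
\[
|g|\lesssim(1+y)\Phi,\qquad|D^2g|\lesssim(1+y)\beta\Phi .
\]
Fix $v$ and $e$, and let $A=(1-\xi^2)^{-2N}(1+y)\Phi$. By \eqref{e:line}, \eqref{e:T2} and \eqref{e:tail}, we have $|g(v+re)|\lesssim A$ for all $r\in\R$. If $|r|\le\beta^{-1/2}$, then $1+|v+re|^2\lesssim1+y$, and \eqref{e:T2} gives $|D^2g(v+re)|\lesssim\beta A$. Hence
\[
|\Lambda^eg(v)|\lesssim\beta A\int_0^{\beta^{-1/2}}r^{1-2s}\dd r+A\int_{\beta^{-1/2}}^\infty r^{-1-2s}\dd r=\frac{\beta^sA}{2s(1-s)} .
\]
The lemma follows from \eqref{e:Qs} and the Cauchy--Schwarz inequality. We use \eqref{e:moments}, together with \eqref{e:IjF} and \eqref{e:L2} for $j=k+s$ and $j=k$.
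\end{proof}

\section{Proofs of the main results}\label{s:proofs}

We attach to a solution of the Boltzmann equation a solution $\Phi$ of \eqref{e:Phi}, and we show by a barrier argument that it is an approximate solution.

\subsection{The comparison argument}

Let $\eps_0$ and $T$ be as in Proposition~\ref{p:limit}.

\begin{prop}[Comparison]\label{p:comparison}
There are universal constants $\eps_1>0$ and $d_0$, and a constant $\eps_*>0$ that also depends on $s$, with the following property. Let $d\ge d_0$ and $0\le\eps\le\eps_*$. Let $f(t,v)=F(t,|v|^2)$ be a radial smooth solution on $[0,T_*)$ such that
\begin{equation}\label{e:data}
|F(0,y)-\Phi_0(y)|<\eps_1(1+y)\Phi_0(y)\qquad\text{for all }y\ge0 .
\end{equation}
Let $\hat F=F$ for $y\le1$ and $\hat F=\Phi_0$ for $y>1$, and let $\Phi$ solve \eqref{e:Phi}. Then $T_*\le T$, and
\begin{equation}\label{e:close}
|F-\Phi|\le\frac{\eps_0}2(1+y)\Phi\qquad\text{on }[0,T_*)\times[0,\infty).
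\end{equation}
\end{prop}

\begin{proof}
Let $C_0$ be the universal constant in \eqref{e:E2} below. We set
\[
\eps_1=\frac{\eps_0}2e^{-(C_0+1)T},\qquad\lambda(t)=\eps_1e^{(C_0+1)t},\qquad\varphi=\lambda(t)(1+y)\Phi .
\]
We claim that $|F-\Phi|<\varphi$ for all $t\le T$ with $t<T_*$. If so, $\Phi$ is an $\eps_0$-approximate solution up to any such time. Then $T_*\le T$ by Proposition~\ref{p:limit}(iii), and \eqref{e:close} follows.

The claim holds at $t=0$. On any compact interval of time it holds for large $y$, because there $0\le F\le\Phi_0=\Phi<\varphi$. So, if the claim fails, there are a first time $t_0>0$ and a point $y_0=|v_0|^2$ at which $F-\Phi=\pm\varphi$. On $[0,t_0]$ the function $\Phi$ is an $\eps_0$-approximate solution and \eqref{e:dominated} holds. We may thus use Proposition~\ref{p:limit} and Section~\ref{s:large}. At the point $(t_0,y_0)$,
\begin{equation}\label{e:touch}
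\pm\partial_t(F-\Phi)\ge\partial_t\varphi\ge\Big(C_0+1-\frac\nu8\Big)\varphi .
\end{equation}

Subtracting \eqref{e:Phi} from the Boltzmann equation, we get
\[
\partial_t(F-\Phi)=-(I_k\hat F)(F-\Phi)+\mathcal E_1+\mathcal E_2,
\]
where $I_k\hat F\ge\nu/2$ and
\[
\mathcal E_1=Q_0(f,f)-\cQ(F)+\eps Q_s(f,f),\qquad\mathcal E_2=\cG(F)-\cG(\hat F)-F\,I_k(F-\hat F).
\]

We start with $\mathcal E_2$. The difference $F-\hat F$ vanishes for $y\le1$ and equals $F-\Phi$ for $y>1$. Hence $|F-\hat F|\lesssim\lambda(1+y)^{1-m}$, and $I_j|F-\hat F|\lesssim\lambda(1+y)^{1+j-m}$ for $j\le k$. Both $F$ and $\hat F$ satisfy \eqref{e:dominated}, and $1/\beta\le N(1+y)$. So \eqref{e:tail} gives $I_iF+I_i\hat F\lesssim(1+y)^{1+i}\Phi$ for the integers $0\le i\le k$. Therefore $|\mathcal E_2|\lesssim\lambda(1+y)^{2+k-m}\Phi$, and
\begin{equation}\label{e:E2}
|\mathcal E_2|\le C_0\varphi .
\end{equation}
Only $k$, $N$ and $F_*$ enter this constant, so the definition of $\eps_1$ is not circular.

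We turn to $\mathcal E_1$. Let $g(v)=(\Phi\pm\varphi)(t_0,|v|^2)$. Then $\pm(f-g)\le0$ at time $t_0$, with equality at $v_0$. Thus $\pm\Lambda^e(f-g)(v_0)\le0$ for every $e$. Since $f\ge0$, formula \eqref{e:Qs} gives
\[
\pm Q_s(f,f)(v_0)\le\pm Q_s(f,g)(v_0).
\]
By Lemmas~\ref{l:regular} and~\ref{l:singular}, at the contact point,
\[
\pm\mathcal E_1\lesssim(d^{-1/2}+C_s\eps)(1+y)^2\nu\Phi\le\frac{d^{-1/2}+C_s\eps}{\eps_1}\,(1+y)\nu\,\varphi .
\]
We have $(1+y)\nu\lesssim1+\nu$, because $\nu\lesssim y^{k-m}$ for $y\ge1$. We choose $d_0\ge\max(2k+4,16N+3)$ large and $\eps_*$ small, so that $\pm\mathcal E_1\le\frac18(1+\nu)\varphi$. Altogether,
\[
\pm\partial_t(F-\Phi)\le\Big(C_0+\frac18-\frac{3\nu}8\Big)\varphi\qquad\text{at }(t_0,y_0).
\]
This contradicts \eqref{e:touch}.
\end{proof}

\subsection{The singularity}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $d\ge d_0$. We use the kernel of Section~\ref{s:kernel}, with $\eps=\eps_*$ in the case \eqref{e:B} and $\eps=0$ in the integrable case.

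Let $f_0(v)=\psi(v)\Phi_0(|v|^2)$, where $\psi\in C_c^\infty$ is radial, takes values in $[0,1]$, and equals one for $|v|^2\le1/\eps_1$. Then \eqref{e:data} holds. The quotient $|f_0-\Phi_0|/((1+y)\Phi_0)$ tends to zero at infinity, so its supremum is less than $\eps_1$. Since $1/\Phi_0$ grows polynomially, \eqref{e:data} also holds for all radial functions close to $f_0$ in $\mathcal S$.

Let $f$ be the maximal smooth solution for any non-negative radial datum satisfying \eqref{e:data}. By Proposition~\ref{p:comparison}, $T_*\le T$. Moreover, $\Phi(t,\cdot)$ is tame for all $t<T_*$, and
\begin{equation}\label{e:final}
\tfrac12\Phi\le F\le2\Phi\quad\text{for }y\le1,\qquad F\lesssim y^{1-m}\quad\text{for }y\ge1 .
\end{equation}
Together with \eqref{e:Phibound}, this proves \eqref{e:upper} with $\alpha=4N$.

By \eqref{e:final}, $\la v\ra^{2k+2}f$ stays bounded for $|v|\ge1$. Proposition~\ref{p:lwp} then implies that $\sup_{y\le1}\Phi(t,y)\to\infty$ as $t\to T_*$. We have $\Phi(t,y)\le2\Phi(t,0)$ by \eqref{e:T1}. Hence $\Phi(t,0)$ and $f(t,0)$ tend to infinity.

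It remains to prove \eqref{e:lower}. Since $\Phi(t,0)\to\infty$, \eqref{e:T0} shows that the maximum of $\beta(t,\cdot)$ on $[0,1]$ tends to infinity. It is attained at a point $y_t\le N/\beta(t,y_t)$, so $y_t\to0$. By Lemma~\ref{l:tame},
\[
\frac1{\beta(t,y)}\le\frac1{\beta(t,y_t)}+\frac{|y-y_t|}{4k},\qquad\text{and thus}\qquad\liminf_{t\to T_*}\beta(t,y)\ge\frac{4k}y .
\]
From \eqref{e:T0} and Fatou's lemma we get $\liminf_{t\to T_*}\Phi(t,y)\ge\frac12\Phi_0(1)\,y^{-3k}$ for $0<y\le1$. This gives \eqref{e:lower}, since $y^{-3k}=|v|^{-12n}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Constants may depend on $d$ and on the solution in this proof. Note that $d>2\alpha$. Smooth solutions conserve mass and energy. By \eqref{e:upper}, $f(t)$ is then bounded in $L^p$ for $1\le p<d/\alpha$. The entropy is bounded above because $f\ln f\le f^2$.

Since $f$ is bounded for $|v|\ge1$, the weighted estimates follow from a bound on all moments. The conservation of mass and \eqref{e:upper} give $f*|\cdot|^{\gamma+2}\le C(1+|v|^{-\alpha})$. For $q\ge2$, the usual weak formulation of $Q$ (see \cite{V98}) and Taylor's formula yield
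\[
\frac{\mathrm d}{\mathrm dt}\int f\la v\ra^q\dd v\le C\iint f(v)f(v_*)|v-v_*|^{\gamma+2}\la v\ra^{q-2}\dd v_*\dd v\le C+C\int f\la v\ra^q\dd v .
\]
So the moments are bounded on $[0,T_*)$.
\end{proof}

\appendix

\section{Short time existence}\label{s:appendix}

We prove Proposition~\ref{p:lwp}. In this appendix, constants may depend on $d$, $k$, $s$, $\eps$ and on the indices of the norms
\[
\|f\|_{\ell,q}=\max_{i\le\ell}\ \sup_v\ \la v\ra^q|\nabla^if(v)| .
\]
We set $q_0=2k+2$, so that $q_0\le d-2$. Let
\[
a_f(v,e)=\EE\big[J^{e_2}_{k+s}f(v)\,\big|\,e_1=e\big]=c\int_{e^\perp}f(v+w)|w|^{2k+2s-(d-1)}\dd w .
\]
We isolate the short jumps in \eqref{e:Qs} and write $Q(f,g)=L_fg+R(f,g)$, where
\[
L_fg(v)=\eps\,\EE\Big[a_f(v,e_1)\int_0^1\big(g(v+re_1)+g(v-re_1)-2g(v)\big)K(r)\dd r\Big],\qquad K(r)=r^{-1-2s}.
\]
Both terms are bilinear and commute with translations, so they obey the Leibniz rule.

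\begin{lemma}[Weighted bounds]\label{l:weighted}
For Schwartz functions $f$ and $g$, and for $q\ge q_0$,
\begin{align}
|a_f|&\le C\|f\|_{0,q_0},\label{e:A1}\\
\|R(f,g)\|_{0,q}&\le C\big(\|f\|_{0,q_0}\|g\|_{0,q}+\|f\|_{0,q}\|g\|_{0,q_0}\big).\label{e:A2}
\end{align}
If $f$ is radial, we also have
\begin{equation}\label{e:A3}
|\nabla_v^2a_f|\le C\|f\|_{0,d+2}.
\end{equation}
\end{lemma}

\begin{proof}
The convolution of two non-negative, radially non-increasing functions is largest at the origin. This gives \eqref{e:A1}, since $2k+2s<q_0$. We also recall the standard bound for Riesz potentials
\begin{equation}\label{e:riesz}
\EE J_j^{e_1}|f|(v)\le C\|f\|_{0,q_0}\int\la v+w\ra^{-q_0}|w|^{2j-d}\dd w\le C\|f\|_{0,q_0}\la v\ra^{2j-q_0}\qquad\text{for }0<2j<q_0 .
\end{equation}

By \eqref{e:A1} and \eqref{e:riesz}, the terms of $R(f,g)$ that contain the factor $g(v)$ satisfy \eqref{e:A2}. The other terms are bounded by expressions $C\,\EE[J_i^{e_1}|g|\,J_j^{e_2}|f|]$ with $i,j>0$ and $i+j\le k+1$. For the long jumps in \eqref{e:Qs} we take $i=1-s$ and $j=k+s$. Consider the part of such an integral where $|v'|\ge|v_*'|$. The conservation of energy gives $|v|\le\sqrt2|v'|$ there, and hence $\la v\ra^2+z_1\le C\la v'\ra^2$. The integral in $z_1$ is then at most $C\|g\|_{0,q}\la v\ra^{2i-q}$. By \eqref{e:riesz}, this part is at most $C\|g\|_{0,q}\|f\|_{0,q_0}\la v\ra^{-q}$. The other part is symmetric, and \eqref{e:A2} follows.

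Now let $f=F(|v|^2)$ and $v=v_ee+v_\perp$. Then
\[
a_f(v,e)=c\int_{e^\perp}F(v_e^2+|w|^2)\,|w-v_\perp|^{2k+2s-(d-1)}\dd w .
\]
Derivatives in $v_\perp$ fall on the second factor. Derivatives in $v_e$ produce powers of $v_e$ and derivatives of $F$. We remove the latter by writing
\[
F'(v_e^2+|w|^2)=\frac w{2|w|^2}\cdot\nabla_w\big[F(v_e^2+|w|^2)\big]
\]
and integrating by parts, at most twice. We obtain
\[
|\nabla_v^2a_f|\le C\|f\|_{0,d+2}\sum_{i+j\le4}\int_{e^\perp}\la w\ra^{-d}|w|^{-i}|w-v_\perp|^{2k+2s-j-(d-1)}\dd w .
\]
Each integral is largest at $v_\perp=0$, where it is finite because $4<2k+2s<d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lwp}]
For $\iota\in(0,1)$, we replace $K$ by $(r+\iota)^{-1-2s}$. Then $L_fg$ satisfies \eqref{e:A2} too, with a constant that depends on $\iota$. The equation becomes an ordinary differential equation for each norm $\|\cdot\|_{\ell,q}$ with $q\ge q_0$. Its solution $f$ is radial, and it stays in $\mathcal S$ as long as $\|f\|_{0,q_0}$ is finite. It is non-negative, because the right hand side is the sum of a bilinear term with a non-negative kernel and the product of $f$ with a bounded function.

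We derive estimates that do not depend on $\iota$. By \eqref{e:A1}, $|L_f\la v\ra^{-q}|\le C\|f\|_{0,q_0}\la v\ra^{-q}$. The maximum principle for $\partial_t-L_f$ and \eqref{e:A2} give
\[
\frac{\mathrm d}{\mathrm dt}\|f\|_{0,q}\le C\|f\|_{0,q_0}\|f\|_{0,q}\qquad\text{for }q\ge q_0 .
\]
Hence all the norms $\|f\|_{0,q}$ are bounded on $[0,t_1]$, where $t_1=c/\|f_0\|_{0,q_0}$.

For the derivatives we use Bernstein's method; see \cite{CDV} for its use with integro-differential operators. Let $\ell\ge1$, $q\ge d+2$ and $g=\nabla^\ell f$. We have $L_f|g|^2=2g\cdot L_fg+\mathcal D$, where
\[
\mathcal D=\eps\,\EE\Big[a_f\int_0^1\big(|g(v+re_1)-g(v)|^2+|g(v-re_1)-g(v)|^2\big)K(r)\dd r\Big].
\]
The function $(\partial_t-L_f)g$ is the sum of $\nabla^\ell R(f,f)$ and of terms $L_{\nabla^if}\nabla^{\ell-i}f$ with $1\le i\le\ell$. Except for $i=1$, they are all bounded by $C\|f\|_{\ell-1,q}\|f\|_{\ell,q}\la v\ra^{-q}$. Here we use \eqref{e:A2} for $R$, \eqref{e:A3} for $i=2$, and \eqref{e:A1} for $i\ge3$.

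For $i=1$, let $u=\nabla^{\ell-1}f$ and $\bar K(r)=\int_r^1K$. An integration by parts gives
\[
\int_0^1\big(u(v+re)+u(v-re)-2u(v)\big)K\dd r=\int_0^1\big(\partial_eu(v+re)-\partial_eu(v-re)\big)\bar K\dd r .
\]
We have $\int_0^1\bar K^2/K\le C\int_0^1(r+\iota)^{1-2s}\dd r\le C$. Since $a_f\ge0$, Glaeser's inequality gives $|\nabla_va_f|^2\le2a_f\sup|\nabla_v^2a_f|$. By the Cauchy--Schwarz inequality and \eqref{e:A3},
\[
|L_{\nabla f}u|\le C\|f\|_{0,d+2}^{1/2}\,\mathcal D^{1/2}.
\]
After multiplication by $|g|$, this term is absorbed by $\mathcal D$ through Young's inequality. We arrive at
\[
(\partial_t-L_f)|g|^2\le C\|f\|_{\ell-1,q}\|f\|_{\ell,q}^2\la v\ra^{-2q}.
\]
By the maximum principle, Gr\"onwall's inequality and induction on $\ell$, all the norms $\|f\|_{\ell,q}$ are bounded on $[0,t_1]$, uniformly in $\iota$. The equation bounds the same norms of $\partial_tf$. We let $\iota\to0$ along a subsequence and obtain a radial smooth solution on $[0,t_1]$.

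If $f$ and $\tilde f$ are two smooth solutions, radial or not, their difference $w$ solves
\[
\partial_tw-L_fw=L_w\tilde f+R(f,w)+R(w,\tilde f).
\]
By \eqref{e:A1} and \eqref{e:A2}, the right hand side is bounded by $C\|w\|_{0,q_0}\la v\ra^{-q_0}$ on compact intervals of time. Uniqueness follows from the maximum principle and Gr\"onwall's inequality. Finally, we can restart the solution at any time $t<T_*$. This gives $T_*-t\ge c/\|f(t)\|_{0,q_0}$, which proves the last statement.
\end{proof}

\end{document}
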